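\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[british]{babel}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Cst}{\textup C^*}
\newcommand{\Cred}{\textup C^*_{\textup r}}
\newcommand{\Comp}{\mathbb K}
\newcommand{\Hils}{\mathcal H}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
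\DeclareMathOperator{\Hom}{Hom}

\title{Groupoid $C^*$-algebras without \'etale models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $\Cst$-algebra of the $ax+b$ group is not Morita equivalent to the $\Cst$-algebra of any twisted \'etale groupoid, Hausdorff or not. For Hausdorff groupoids, we also give a separable unital example whose irreducible representations have dimension at most two. Finally, let $\Gamma$ be a Lie group. We prove that all the crossed products $C_0(Z)\rtimes_{\textup r}\Gamma$ are Morita equivalent to $\Cst$-algebras of twisted Hausdorff \'etale groupoids if and only if the identity component of $\Gamma$ is a torus.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The invertible $\Cst$-correspondences are the Morita equivalences, so a theory of correspondences sees a $\Cst$-algebra only up to Morita equivalence. Holkar~\cite{Holkar} constructs $\Cst$-correspondences between the $\Cst$-algebras of locally compact groupoids with Haar systems, Hausdorff or not, from bispaces that carry families of measures. For \'etale groupoids there is a simpler theory, in which all the measures are counting measures~\cite{AKM}. How much is lost by keeping to the \'etale case?

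A non-discrete group is never equivalent to an \'etale groupoid. Its $\Cst$-algebra may still come from one, as it does for compact groups and for abelian groups. We say that a $\Cst$-algebra has an \emph{\'etale model} if it is Morita equivalent to the $\Cst$-algebra of a twisted \'etale groupoid. Does every groupoid $\Cst$-algebra have an \'etale model? Does every separable nuclear $\Cst$-algebra have one?

There is much positive evidence. Separable $\Cst$-algebras of continuous trace have \'etale models~\cite{RT}, and so do separable Fell algebras~\cite{HKS} and classifiable simple $\Cst$-algebras~\cite{Li}. Li and Renault~\cite{LR} find Cartan subalgebras, and hence \'etale models, for the $\Cst$-algebras of many connected Lie groups.

The negative results that we know are of a different kind. Buss and Sims~\cite{BS} show that twists cannot be left out. There are homogeneous $\Cst$-algebras without Cartan subalgebras~\cite{LR}, but they have continuous trace and so have \'etale models. Buss, Garcia and Pacheco~\cite{BGP1,BGP2} show that von Neumann algebras such as $\mathbb B(\ell^2)$ are not \emph{isomorphic} to reduced twisted groupoid $\Cst$-algebras. Donvil and Vaes~\cite{DV} construct $\mathrm{II}_1$ factors that are not von Neumann algebras of twisted discrete measured groupoids. A separable nuclear $\Cst$-algebra with a Cartan subalgebra satisfies the Universal Coefficient Theorem~\cite{BL}, but so does every separable $\Cst$-algebra of type~I. We know of no earlier example of a nuclear $\Cst$-algebra without an \'etale model.

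\smallskip
We answer both questions in the negative, by means of two obstructions that are invariant under Morita equivalence.

The first is an index. Let $A$ be an extension of a continuous trace algebra with spectrum in $\R$ by a sum of algebras of compact operators. Theorem~\ref{thm:index} says that if $A$ has an \'etale model, then the index map of this extension is zero. It follows that \emph{the Wiener--Hopf algebra and the $\Cst$-algebra of the $ax+b$ group have no \'etale model} (Corollary~\ref{cor:axb}). Here the \'etale groupoid need not be Hausdorff or second countable, and the norm may be the full one, the reduced one or any norm in between. The idea is that a non-zero index has to come from an isotropy arrow of infinite order, and the spectrum of $A$ has no room for the representations that such an arrow produces.

The second obstruction is a characteristic class. It gives \emph{a separable unital $\Cst$-algebra with no Hausdorff \'etale model, whose irreducible representations have dimension at most two} (Theorem~\ref{thm:multiplicity}). Vector bundles over spheres are used in~\cite{LR} to rule out Cartan subalgebras. We place such a bundle near a point of the spectrum where Fell's condition fails, so that no Morita equivalence can remove it.

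Together, the two obstructions give a complete answer for Lie groups acting on spaces. \emph{All the reduced crossed products of a Lie group with commutative coefficients have Hausdorff \'etale models if and only if its identity component is a torus} (Theorem~\ref{thm:main}). Thus the Haar systems and families of measures of~\cite{Holkar} cannot be avoided by changing the groupoid, even if one allows twists and Morita equivalences that do not come from bispaces.

We do not decide whether every separable $\Cst$-algebra is Morita equivalent to the $\Cst$-algebra of a twisted groupoid with an arbitrary Haar system. Nor do we know whether the second obstruction holds for non-Hausdorff groupoids.

\smallskip
The article is arranged as follows.

\paragraph{Section 1 (Preliminaries):}
We fix conventions and recall induction from isotropy groups. We then prove two lemmas on projective representations of discrete groups.

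\paragraph{Section 2 (\'Etale models):}
We establish the two obstructions and then the theorem on Lie groups.

\paragraph{Section 3 (Examples):}
We discuss the Toeplitz algebra, affine groups, foliations and essentially normal operators.

\section{Preliminaries}

\subsection{Twisted \'etale groupoids}

An \emph{\'etale groupoid} is a topological groupoid $G$ whose unit space $X$ is locally compact and Hausdorff, and whose range and source maps $r,s$ are local homeomorphisms. We do not assume that $G$ is Hausdorff or second countable. For $x\in X$ we write $G_x=s^{-1}(x)$, $G_x^x$ for the isotropy group and $[x]$ for the orbit. A \emph{bisection} is an open set on which $r$ and $s$ are injective.

A \emph{twist} is a Fell line bundle $L$ over $G$. Its unit circle bundle $\Sigma$ is a groupoid, and $\Sigma_x^x$ is a central extension of $G_x^x$ by $\T$. The convolution algebra $C_c(G,L)$ is spanned by the continuous compactly supported sections on bisections, extended by zero. It acts on $\ell^2(G_x,L)$ by the regular representation $\lambda_x$. These representations separate the elements of $C_c(G,L)$ and define the reduced norm.

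\begin{definition}
A \emph{$\Cst$-algebra of $(G,L)$} is the completion of $C_c(G,L)$ in a $\Cst$-norm that dominates the reduced norm.
\end{definition}

Let $B$ be such an algebra. It contains $C_0(X)$, and $C_0(X)$ contains an approximate unit for $B$. If $G$ is Hausdorff, then
\[
E(b)(x)=\langle\delta_x,\lambda_x(b)\delta_x\rangle
\]
is a continuous function of $x$ for every $b\in B$, because this holds for $b\in C_c(G,L)$.

\subsection{Induced representations}

A \emph{projective representation} of $G_x^x$ is a unitary representation of $\Sigma_x^x$ in which each $z\in\T$ acts by the scalar $z$. The regular one acts on $\ell^2(G_x^x,L)$ and generates $\Cred(G_x^x,L)$. A projective representation is \emph{tempered} if it is weakly contained in the regular one.

For a representation $\pi$ of $B$ on $\Hils$, let
\[
\Hils_x=\{\xi\in\Hils:\pi(f)\xi=f(x)\xi\text{ for all }f\in C_0(X)\}.
\]
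Suppose that $b$ is supported in a bisection through $\gamma$ and that $b(\gamma)\in\Sigma$. Then $\pi(b)$ restricts to a unitary $\Hils_{s(\gamma)}\to\Hils_{r(\gamma)}$ that depends only on $b(\gamma)$. In this way $\Sigma$ acts on the spaces $\Hils_x$, and $\Hils_x$ carries a projective representation of $G_x^x$.

Conversely, a projective representation $\tau$ of $G_x^x$ on $\Hils_\tau$ gives an action of $\Sigma$ on the spaces $\Sigma_x^y\times_{\Sigma_x^x}\Hils_\tau$, $y\in[x]$. So it gives a representation $\Ind_x\tau$ of $C_c(G,L)$ on their direct sum. This is the twisted form of the induction correspondence in~\cite{Holkar}; see also~\cite{CN}. The regular projective representation induces $\lambda_x$. The following facts are standard.

\begin{lemma}\label{lem:ind}
Let $B$ be a $\Cst$-algebra of $(G,L)$ and let $x\in X$.
\begin{enumerate}[label=\textup{\roman*)}]
\item The subrepresentations of $\Ind_x\tau$ are the representations induced from subrepresentations of $\tau$. If $\Ind_x\tau\cong\Ind_x\tau'$, then $\tau\cong\tau'$.
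\item Induction is a continuous injection from the spectrum of $\Cred(G_x^x,L)$ to the spectrum of $B$. The kernels of the representations in its image intersect in $\ker\lambda_x$.
\item An irreducible representation of $B$ with $\Hils_x\ne0$ is induced from $\Hils_x$.
\item Let $\pi$ be irreducible with $\pi(B)\subseteq\Comp(\Hils)$. Then $\Hils$ is the direct sum of the spaces $\Hils_y$, and these are finite-dimensional. The points $y$ with $\Hils_y\neq0$ form one orbit, which meets every compact set in a finite set.
\end{enumerate}
\end{lemma}

In case (iv) we say that $\pi$ is \emph{supported} on that orbit.

\begin{proof}
An intertwining operator respects the spaces $\Hils_y$ and the action of $\Sigma$, so it is determined by its restriction to $\Hils_x$. This gives (i).

Compressing $\lambda_x$ to $\ell^2(G_x^x,L)$ gives a completely positive contraction $R\colon B\to\Cred(G_x^x,L)$. For tempered $\tau$, the compression of $\Ind_x\tau(b)$ to the generating subspace $\Hils_\tau$ is $\tau(R(b))$. Hence $\Ind_x\tau$ extends to $B$, with kernel
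\[
\{b\in B:\tau(R(c^*b^*bc))=0\text{ for all }c\in B\}.
\]
This formula and (i) give (ii).

The subspace $\bigoplus_{y\in[x]}\Hils_y$ is invariant, which gives (iii). In (iv), $\pi(C_0(X))$ is a non-degenerate commutative algebra of compact operators, so the assertions follow from the spectral theorem and (iii).
\end{proof}

\subsection{Projective representations of discrete groups}

Let $H$ be a discrete group with a fixed central extension $\tilde H$ by $\T$. In this subsection, `representation' means projective representation with respect to $\tilde H$, unless we say otherwise.

\begin{lemma}\label{lem:group}
\begin{enumerate}[label=\textup{\roman*)}]
\item If the regular representation has an irreducible subrepresentation, then $H$ is finite.
\item If some non-zero tempered representation is finite-dimensional, then $H$ is amenable and all representations are tempered.
\item If the irreducible tempered representations have bounded dimension, then $H$ has an abelian subgroup of finite index.
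\end{enumerate}
\end{lemma}

\begin{proof}
(i) The regular representation generates a finite von Neumann algebra, so an irreducible subrepresentation $\tau$ is finite-dimensional. Its matrix coefficients vanish at infinity, whereas $\sum_{i,j}|\tau(h)_{ij}|^2=\dim\tau$ for all $h$. So $H$ is finite.

(ii) If $\tau$ is tempered and finite-dimensional, then the ordinary representation $\tau\otimes\bar\tau$ is tempered by Fell's absorption principle, and it contains the trivial representation. So $H$ is amenable. The last claim follows from another use of the absorption principle.

(iii) By absorption, $\Cred(H)$ embeds in the tensor product of the twisted reduced algebra with its conjugate. So it is subhomogeneous, and it equals $\Cst(H)$ by (ii). A discrete group of type~I has an abelian subgroup of finite index by Thoma's theorem~\cite{Thoma}.
\end{proof}

Recall that a group is \emph{locally finite} if its finitely generated subgroups are finite.

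\begin{lemma}\label{lem:arc}
Assume that $H$ has an abelian subgroup of finite index and is not locally finite. Let $\tau$ be an irreducible representation of finite dimension. Suppose that the dimension is constant on a neighbourhood of $\tau$ in the space of classes of irreducible representations. Then there is a continuous injection $t\mapsto\tau_t$ from an interval $[-\varepsilon,\varepsilon]$ into this space with $\tau_0=\tau$.
\end{lemma}

\begin{proof}
Let $N$ be an abelian normal subgroup of finite index. It is not a torsion group, so $\Theta=\Hom(N,\R)$ is non-zero. Let $\Delta\supseteq N$ be the kernel of the action of $H$ on $\Theta$ by conjugation. A real vector space is not a finite union of proper subspaces. So there is a non-zero $\theta\in\Theta$ that is fixed by no element of $H\setminus\Delta$. Composing $\theta$ with the transfer $\Delta\to N$ and dividing by $[\Delta:N]$ extends it to a homomorphism $\Delta\to\R$, which we also call $\theta$.

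Let $\tilde\Delta$ be the preimage of $\Delta$ in $\tilde H$. Let $\rho$ be an irreducible subrepresentation of $\tau|_{\tilde\Delta}$, of dimension $d$. Put
\[
\rho_t=\mathrm e^{\mathrm it\theta}\rho,\qquad \tau_t=\Ind_{\tilde\Delta}^{\tilde H}\rho_t .
\]
The $\tau_t$ act on a fixed space and depend continuously on $t$. By Frobenius reciprocity, $\tau_0$ contains $\tau$.

Fix $g\in\tilde H\setminus\tilde\Delta$, and choose $n$ over $N$ with $\theta(g^{-1}ng)\ne\theta(n)$. If the conjugate $g\rho_t$ is equivalent to $\rho_t$, then
\[
\mathrm e^{\mathrm itd(\theta(g^{-1}ng)-\theta(n))}=\det\rho(n)/\det\rho(g^{-1}ng).
\]
This confines $t$ to a discrete set. There are only finitely many cosets $g\tilde\Delta$ to consider, so $\tau_t$ is irreducible for small $t\ne0$ by Mackey's criterion. These representations converge to $\tau$ as $t\to0$, so $\dim\tau=\dim\tau_t=\dim\tau_0$. Hence $\tau_0=\tau$ is irreducible too, and $g\rho\not\cong\rho$ for $g\notin\tilde\Delta$.

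Suppose that $\tau_{t_k}\cong\tau_{t'_k}$, where $t_k\ne t_k'$ and both sequences tend to $0$. After passing to a subsequence, $g\rho_{t_k}\cong\rho_{t_k'}$ for a fixed $g$. Then $g\rho$ and $\rho$ have the same character, so $g\in\tilde\Delta$ and $\rho_{t_k}\cong\rho_{t_k'}$. Taking determinants gives $\mathrm e^{\mathrm id(t_k-t_k')\theta(n)}=1$ for all $n$. This is impossible for large $k$ if $\theta(n)\ne0$.
\end{proof}

\subsection{Morita equivalence}\label{sec:morita}

We use~\cite{Dixmier,RW} for the following facts. A Morita equivalence identifies spectra and lattices of ideals. Corresponding ideals are Morita equivalent, and so are corresponding quotients. It preserves the properties of being liminal, of having continuous trace, and of being a $c_0$-direct sum of algebras $\Comp(\Hils_i)$. In an algebra of continuous trace, the norm of an element is a continuous function on the spectrum that vanishes at infinity. The rank of a projection is finite and locally constant.

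A Morita equivalence also induces isomorphisms in K-theory, without any countability assumption~\cite{Exel}. They come from the inclusions into the linking algebra, so they are compatible with the six-term exact sequences of corresponding ideals.

\section{\'Etale models}

\begin{definition}
A $\Cst$-algebra $A$ has an \emph{\'etale model} if it is Morita equivalent to a $\Cst$-algebra of some twisted \'etale groupoid $(G,L)$. The model is \emph{Hausdorff} if $G$ is Hausdorff.
\end{definition}

\begin{remark}
A separable $\Cst$-algebra with a Cartan subalgebra is the reduced $\Cst$-algebra of a twisted Hausdorff \'etale groupoid~\cite{Renault}. So if a separable $A$ has no Hausdorff \'etale model, then none of $A$, $M_n(A)$ and $A\otimes\Comp$ has a Cartan subalgebra.
\end{remark}

\subsection{The index obstruction}

\begin{definition}
A Hausdorff space $Y$ is \emph{thin} if every non-empty compact set $Y'\subseteq Y$ has a point which is not an interior point of any arc contained in $Y'$.
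\end{definition}

Here the interior points of an arc are the points other than its two ends. Subspaces of $\R$ are thin, as one sees by taking the maximum of $Y'$. Spaces that contain no arcs are thin. The circle is not.

In the next two lemmas, $B$ is a $\Cst$-algebra of $(G,L)$ and $I\subseteq B$ is an ideal of the form $\bigoplus_i\Comp(\Hils_i)$. We assume that $B/I$ has continuous trace and that its spectrum $Y$ is thin. Let $F\subseteq X$ be the closed set with $I\cap C_0(X)=C_0(X\setminus F)$.

\begin{lemma}\label{lem:locfin}
Let $x\in F$. Then $[x]$ meets every compact set in a finite set, and $G_x^x$ is locally finite.
\end{lemma}

\begin{proof}
The image of $C_0(X)$ in $B/I$ is $C_0(F)$. Evaluation at $x$ extends to a pure state of $B/I$, whose GNS representation has $\Hils_x\ne0$. Since $B/I$ is liminal, Lemma~\ref{lem:ind}(iv) gives the first claim.

Let $Y_x\subseteq Y$ be the set of representations supported on $[x]$. It is non-empty. It is closed, being the set of representations that annihilate $C_0(X\setminus[x])$. Choose $f\in C_c(X)$ with $f(x)=1$ and $f=0$ on the rest of $[x]$. In each representation in $Y_x$, the function $f$ acts as the projection onto $\Hils_x$. So $f$ defines a nowhere vanishing projection in the quotient of $B/I$ with spectrum $Y_x$. Therefore $Y_x$ is compact, and $\dim\Hils_x$ is locally constant and bounded on $Y_x$.

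We may assume that $H=G_x^x$ is infinite. Then $\lambda_x$ has no irreducible subrepresentation, by Lemmas~\ref{lem:ind}(i) and~\ref{lem:group}(i). Every non-degenerate representation of $I$ is a direct sum of irreducible ones, so $\lambda_x(I)=0$. Hence every irreducible tempered projective representation of $H$ induces a point of $Y_x$, and these representations have bounded dimension.

By Lemma~\ref{lem:group}, $H$ has an abelian subgroup of finite index and all its projective representations are tempered. So induction is a continuous bijection from the spectrum of $\Cred(H,L)$ onto $Y_x$, and the dimension is locally constant on this spectrum. If $H$ were not locally finite, Lemma~\ref{lem:arc} would make every point of $Y_x$ an interior point of an arc in $Y_x$. This is impossible because $Y$ is thin.
\end{proof}

Let $B^+$ denote the algebra obtained by adjoining a unit to $B$.

\begin{lemma}\label{lem:blocks}
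Let $a\in M_n(C_c(G,L))$. There is $a'\in M_n(C_c(G,L))$ with $a-a'\in M_n(I)$ such that the unital $*$-subalgebra of $M_n(B^+)$ generated by $a'$ embeds in a product of matrix algebras of bounded size.
\end{lemma}

\begin{proof}
The entries of $a$ are sums of finitely many sections $b_i$, where $b_i$ is supported in a compact subset $C_i$ of a bisection $U_i$. We enlarge the list so that $C=\bigcup_iC_i$ satisfies $C=C^{-1}$. For $x\in X$, let $P(x)$ be the smallest subset of $G_x$ that contains $x$ and is stable under left multiplication by $C$.

If $x\in F$, then $P(x)$ is finite. Indeed, by Lemma~\ref{lem:locfin}, only finitely many arrows of $C$ have their source in $[x]$. They generate a finite groupoid because the isotropy groups on $[x]$ are locally finite.

We claim that if $P(x)$ is finite, then $|P(x')|\le|P(x)|$ for all $x'$ near $x$. Choose a bisection $O_\gamma$ through each $\gamma\in P(x)$, with $O_x\subseteq X$. For $x'$ near $x$, let $\gamma(x')$ be the arrow of $O_\gamma$ with source $x'$. Fix $\gamma$ and $i$. There are two cases.
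\begin{itemize}
\item Suppose that $r(\gamma)\notin s(C_i)$. The set $s(C_i)$ is closed, so $r(\gamma(x'))\notin s(C_i)$ for $x'$ near $x$.
\item Suppose that $r(\gamma)\in s(C_i)$. Then the bisection $U_iO_\gamma$ contains some $\gamma'\in P(x)$. It meets $O_{\gamma'}$ in an open neighbourhood of $\gamma'$. So $U_i\gamma(x')=\{\gamma'(x')\}$ for $x'$ near $x$.
\end{itemize}
Thus for $x'$ near $x$, the set $\{\gamma(x'):\gamma\in P(x)\}$ contains $x'$ and is stable under $C$. This proves the claim.

It follows that $|P(x)|$ has a bound $m\ge1$ on the compact set $F\cap s(C)$, and that
\[
V=\{x\in X:|P(x)|\le m\}
\]
is open. For $\gamma\in P(x)$ we have $P(r(\gamma))=P(x)\gamma^{-1}$. Hence $G'=\bigcup_{x\in V}P(x)$ is a subgroupoid whose source fibres have at most $m$ elements.

Choose $\varphi\in C_c(V)$ with $\varphi=1$ on $F\cap s(C)$, and put $a'=a\varphi$. Let $c_i=b_i-b_i\varphi$. Then $c_i^*c_i\in C_0(X)$ vanishes on $F$, so $c_i\in I$ and $a-a'\in M_n(I)$. The entries of $a'$ vanish outside $G'$.

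Consider the $*$-algebra of all elements of $C_c(G,L)$ that vanish outside $G'$. Under this algebra, $\ell^2(G_x,L)$ splits into invariant subspaces of dimension at most $m$, given by the orbits of left multiplication by $G'$. The regular representations separate the elements of $C_c(G,L)$. So the algebra generated by $1$ and $a'$ embeds in a product of matrix algebras of size at most $nm$.
\end{proof}

\begin{theorem}\label{thm:index}
Let $A$ be a $\Cst$-algebra with an ideal $I$ of the form $\bigoplus_i\Comp(\Hils_i)$. Assume that $A/I$ has continuous trace and thin spectrum. If $A$ has an \'etale model, then the index map $K_1(A/I)\to K_0(I)$ is zero.
\end{theorem}

\begin{proof}
By Section~\ref{sec:morita}, we may assume that $A=B$ is a $\Cst$-algebra of $(G,L)$. By density, each class in $K_1(B/I)$ is represented by an element $T=1+a$ that is invertible modulo $M_n(I)$, where $a\in M_n(C_c(G,L))$. We may replace $a$ by the element $a'$ of Lemma~\ref{lem:blocks}.

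Let $\pi_i$ be the representation of $M_n(B^+)$ on $\Hils_i^n$. The operator $\pi_i(T)$ is Fredholm. The image of our class in $K_0(I)=\bigoplus_i\Z$ is the family of the indices of these operators.

By the Amitsur--Levitzki theorem, the unital $*$-algebra generated by $T$ satisfies a standard polynomial identity. This identity is multilinear, so it holds in the von Neumann algebra $M$ generated by $\pi_i(T)$. Thus $M$ does not contain arbitrarily large matrix algebras, and so $M$ is finite. The support and range projections of $\pi_i(T)$ are equivalent in $M$. Since $M$ is finite, their complements are equivalent too. Therefore $\dim\ker\pi_i(T)=\dim\ker\pi_i(T)^*$.
\end{proof}

Let $\R$ act on $(-\infty,\infty]$ by translation, fixing $\infty$. The \emph{Wiener--Hopf algebra} is, up to Morita equivalence, the crossed product
\[
\mathcal W=C_0((-\infty,\infty])\rtimes\R.
\]
The \emph{$ax+b$ group} is the group of the maps $x\mapsto ax+b$ of $\R$ with $a>0$. The indices in the next proof are well known; for the $ax+b$ group they go back to Diep~\cite{Diep}.

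\begin{corollary}\label{cor:axb}
Neither $\mathcal W$ nor the $\Cst$-algebra of the $ax+b$ group has an \'etale model.
\end{corollary}

\begin{proof}
The ideal $C_0(\R)\rtimes\R\cong\Comp$ of $\mathcal W$ has quotient $\Cst(\R)\cong C_0(\R)$. The algebra $C_0((-\infty,\infty])$ is contractible, so $K_*(\mathcal W)=0$ by Connes' Thom isomorphism~\cite{Connes}. Hence the index map $\Z\cong K_1(C_0(\R))\to K_0(\Comp)$ is an isomorphism, and Theorem~\ref{thm:index} applies.

By the Fourier transform, the $\Cst$-algebra of the $ax+b$ group is $C_0(\R)\rtimes\R$ for the action by dilations. The complement of $0$ gives an ideal $\Comp\oplus\Comp$ with quotient $\Cst(\R)$. Restriction to $[0,\infty)$ maps this extension onto that of $\mathcal W$ and is an isomorphism on the quotients. So its index map is non-zero as well.
\end{proof}

\subsection{The multiplicity obstruction}

An orbit of an \'etale groupoid may support many irreducible representations. We first construct a space $W$ containing a $4$-sphere, in such a way that no two points of the sphere can be supported on the same orbit.

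For a compact metric space $P$, choose finite $1/k$-dense subsets $D_k\subseteq P$ and put
\[
P^\sharp=(P\times\{0\})\cup\bigcup_{k\ge1}(D_k\times\{1/k\})\subseteq P\times[0,1].
\]
The isolated points of $P^\sharp$ are dense, and the other points form a copy of $P$. Let $P_0=[0,1]$ and $P_{n+1}=P_n^\sharp$, so that $P_0\subseteq P_1\subseteq\dotsb$.

Let $S$ be the $4$-sphere, and let $(x_n)_{n\ge1}$ be a dense sequence of distinct points in $S$. For each $n$, take a copy $Q_n$ of $P_n$, scaled to diameter $1/n$. Attach it to $S$ by identifying $0\in P_0$ with $x_n$, and measure distances between different pieces through the attaching points. The result is a compact metric space $W$. Collapsing each $Q_n$ to $x_n$ gives a retraction $\rho\colon W\to S$.

\begin{lemma}\label{lem:rigid}
Consider an equivalence relation on $W$ such that
\begin{enumerate}[label=\textup{\alph*)}]
\item the saturation of every open set is open;
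\item every equivalence class that has a relatively isolated point is finite.
\end{enumerate}
Then each point of $S$ is equivalent only to itself.
\end{lemma}

\begin{proof}
By (a), the closure of a saturated set is saturated. Let $Z$ be closed and saturated, and let $\Omega$ be open with $\Omega\cap Z=\{w\}$. The class of $w$ is the intersection of $Z$ with the saturation of $\Omega$. So it is open in $Z$, and it is finite by (b). Thus the set of isolated points of $Z$ is saturated.

It follows that the Cantor--Bendixson derivatives $W^{(k)}$ are saturated. So is the closure $Z_k$ of the set of isolated points of $W^{(k)}$. Write $Q_{n,m}$ for the copy of $P_m$ in $Q_n$. Then
\[
W^{(k)}=S\cup\bigcup_{n}Q_{n,\max(n-k,0)},\qquad Z_k=S\cup\bigcup_{n>k}Q_{n,n-k}.
\]
Hence the sets
\[
S=\bigcap_kZ_k\qquad\text{and}\qquad Q_{n,0}\setminus\{x_n\}=(Z_{n-1}\cap W^{(n)})\setminus Z_n
\]
are saturated. The closure of the second set meets the first in $\{x_n\}$. So $x_n$ is equivalent only to itself.

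Suppose that $w\in S$ is equivalent to $w'\ne w$. Choose disjoint open neighbourhoods $\Omega\ni w$ and $\Omega'\ni w'$. The saturation of $\Omega'$ is a neighbourhood of $w$, so it contains some $x_n\in\Omega$. Then $x_n$ is equivalent to a point of $\Omega'$, which is a contradiction.
\end{proof}

In the next three statements, $G$ is Hausdorff and $B$ is a liminal $\Cst$-algebra of $(G,L)$. We assume that $z$ is a central projection in the multiplier algebra of $B$, and that $zB$ is Morita equivalent to $C(W)$. Thus $zB$ is the algebra of compact operators on a continuous field $(\Hils_w)_{w\in W}$ of Hilbert spaces, and $W$ is open and closed in the spectrum of $B$. Let $\pi_w$ be the representation of $B$ on $\Hils_w$ and let $O_w$ be the orbit on which it is supported. We write $\Hils_w=\bigoplus_{y\in O_w}\Hils_{w,y}$ for the decomposition in Lemma~\ref{lem:ind}(iv).

\begin{lemma}\label{lem:separate}
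Let $w\in S$. Then $O_{w'}\ne O_w$ for every $w'\in W\setminus\{w\}$, and the isotropy groups on $O_w$ are finite.
\end{lemma}

\begin{proof}
Since $B$ is liminal, every irreducible tempered projective representation of an isotropy group is finite-dimensional. By Lemma~\ref{lem:group}(ii), all projective representations of isotropy groups are tempered. So the image of the map in Lemma~\ref{lem:ind}(ii) consists of all irreducible representations supported on $[x]$.

We check the hypotheses of Lemma~\ref{lem:rigid} for the relation $O_w=O_{w'}$. Let $\Omega\subseteq W$ be open and let $J$ be the corresponding ideal of $B$. By Lemma~\ref{lem:ind}(ii), and since $\delta_x$ is cyclic for $\lambda_x$,
\[
U\coloneqq\bigcup_{w\in\Omega}O_w=\{x:\lambda_x(J)\ne0\}=\{x:E(b)(x)\ne0\text{ for some }b\in J\}.
\]
So $U$ is open. The saturation of $\Omega$ is the open set $\{w:\pi_w(C_0(U))\ne0\}$. This proves (a).

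Suppose that $w$ is isolated in its class, and let $y\in O_w$. By Lemma~\ref{lem:ind}(ii), $\Hils_{w,y}$ is an isolated point of the spectrum of $\Cred(G_y^y,L)$. The corresponding ideal is a matrix algebra, so the regular projective representation has an irreducible subrepresentation. By Lemma~\ref{lem:group}(i), $G_y^y$ is finite. Hence the class of $w$ is finite, which proves (b).

Now Lemma~\ref{lem:rigid} gives the first claim. In particular each $w\in S$ is isolated in its class, so the previous paragraph gives the second claim.
\end{proof}

The function $w\mapsto\|\pi_w(g)\|=\max_{O_w}|g|$ is continuous for $g\in C_0(X)$. Therefore:
\begin{equation}\label{eq:avoid}
\text{a compact set disjoint from $O_w$ is disjoint from $O_{w'}$ for $w'$ near $w$.}
\end{equation}

\begin{lemma}\label{lem:constant}
Let $w\in S$, $y\in O_w$ and $H=G_y^y$. Choose disjoint bisections $U_h$ through the arrows $h\in H$. Let $N$ be a relatively compact open neighbourhood of $y$ with $\overline N\cap O_w=\{y\}$. Then the following hold for $w'\in S$ near $w$.
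\begin{enumerate}[label=\textup{\roman*)}]
\item The set $O_{w'}\cap N$ consists of one point $y(w')$, and $y(w')\to y$ as $w'\to w$. The spaces $\Hils_{w',y(w')}$ form a vector bundle.
\item The arrows of the $U_h$ with source $y(w')$ form the whole isotropy group of $y(w')$, and they identify it with $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=\dim\Hils_{w,y}$. Choose $g\in C_c(N)$ with $g=1$ near $y$. By~\eqref{eq:avoid}, the set $O_{w'}\cap N$ lies in any given neighbourhood of $y$ once $w'$ is close enough to $w$. So $\pi_{w'}(g)$ is the projection onto
\[
\Hils_{w',N}=\bigoplus_{y'\in O_{w'}\cap N}\Hils_{w',y'} .
\]
These spaces therefore form a vector bundle of rank $d$ near $w$.

The bisections $U_hU_k$ and $U_{hk}$ agree near $hk$. Hence $H$ acts on the finite set $O_{w'}\cap N$ through the $U_h$. Choose $b_h\in C_c(U_h,L)$ of modulus one near $h$. The operators $\pi_{w'}(b_hg)$ act on $\Hils_{w',N}$ and depend continuously on $w'$. They span $\End(\Hils_{w',N})$ for $w'=w$, and so for all $w'$ near $w$. Thus $H$ acts transitively on $O_{w'}\cap N$.

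Let $j=|O_{w'}\cap N|$ and $y'\in O_{w'}\cap N$. Then $\dim\Hils_{w',y'}=d/j$. The stabiliser of $y'$ in $H$ has order $|H|/j$, and it embeds in $G_{y'}^{y'}$ because the $U_h$ are disjoint.

The group $G_{y'}^{y'}$ is finite by Lemma~\ref{lem:separate}. So Plancherel's formula gives
\[
E(b)(y')=\sum_\tau\frac{\dim\tau}{|G_{y'}^{y'}|}\operatorname{Tr}\bigl(p_\tau\Ind_{y'}\tau(b)p_\tau\bigr)\qquad(b\in B).
\]
Here $\tau$ runs through the irreducible projective representations of $G_{y'}^{y'}$, and $p_\tau$ is the projection onto $\Hils_\tau$. Take $b=zg$. By Lemma~\ref{lem:separate}, only the term belonging to $\pi_{w'}$ is non-zero. Hence
\[
E(zg)(y')=\frac{(d/j)^2}{|G_{y'}^{y'}|}\le\frac{d^2}{j|H|},\qquad E(zg)(y)=\frac{d^2}{|H|}.
\]
The function $E(zg)$ is continuous, so $E(zg)(y')>d^2/(2|H|)$ when $w'$ is close to $w$. This forces $j=1$ and $|G_{y'}^{y'}|<2|H|$. Since $H$ is then a subgroup of $G_{y'}^{y'}$, the two groups are equal.
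\end{proof}

\begin{proposition}\label{prop:chern}
Let $f\in C_c(X)$ be real-valued, and suppose that $1/2$ is not in the spectrum of $zf$. Let $\mathcal V$ be the vector bundle over $W$ defined by the spectral projection of $zf$ for $(1/2,\infty)$. Then the second Chern class of $\mathcal V|_S$ is zero.
\end{proposition}

\begin{proof}
The fibre $\mathcal V_w$ is the sum of the $\Hils_{w,y}$ over the finitely many $y\in O_w$ with $f(y)>1/2$. No point of $O_w$ has $f(y)=1/2$, and the set $\{f\ge1/2\}$ is compact. So~\eqref{eq:avoid} and Lemma~\ref{lem:constant}(i) show that
\[
\{(w,y):w\in S,\ y\in O_w,\ f(y)>1/2\}
\]
is a finite covering space of $S$. It is trivial because $S$ is simply connected. If $y_1,\dots,y_m\colon S\to X$ are its sheets, then $\mathcal V|_S$ is the direct sum of the vector bundles $\mathcal V_i$ with fibres $\Hils_{w,y_i(w)}$.

Fix $i$, and let $d$ be the rank of $\mathcal V_i$. Let $\Phi_w$ be the image of the isotropy group of $y_i(w)$ in the projective unitary group of $\Hils_{w,y_i(w)}$. It is finite and acts irreducibly. By Lemma~\ref{lem:constant}(ii), the $\Phi_w$ are locally the images of a continuous family of homomorphisms from a fixed finite group.

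The conjugacy classes of homomorphisms from a finite group into $\mathrm{PU}(d)$ are open, and the orbit maps have local sections. So the algebra bundle $\End(\mathcal V_i)$ has local trivialisations that carry each $\Phi_w$ to a fixed subgroup $\Phi\subseteq\mathrm{PU}(d)$. Its structure group thus reduces to the normaliser of $\Phi$.

By Schur's lemma, taking commutators of lifts embeds the centraliser of $\Phi$ into $\Hom(\Phi,\T)$. Hence the normaliser of $\Phi$ is finite. As $S$ is simply connected, $\End(\mathcal V_i)$ is trivial. First Chern classes vanish on $S$, so
\[
0=c_2(\End(\mathcal V_i))=2d\,c_2(\mathcal V_i)\quad\text{in }H^4(S;\Z)\cong\Z.
\]
Therefore $c_2(\mathcal V|_S)=\sum_ic_2(\mathcal V_i)=0$.
\end{proof}

Let $K$ be $\mathrm{SU}(2)$ or $\mathrm{SO}(3)$. Let $P_K\to W$ be the pull-back under $\rho$ of the principal $K$-bundle $S^7\to S$ or $S^7/\{\pm1\}\to S$, respectively. For an irreducible representation $\tau$ of $K$ of dimension $d$, let $V_\tau$ be the associated vector bundle over $W$. Let $V$ be this bundle for the standard representation of $\mathrm{SU}(2)$. Then $c_2(V|_S)$ generates $H^4(S;\Z)$, and adding up the squares of the weights gives
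\begin{equation}\label{eq:dynkin}
c_2(V_\tau|_S)=\tfrac16(d-1)d(d+1)\,c_2(V|_S).
\end{equation}
Let $Z_K$ be the one-point compactification of $\N\times P_K$. It is a compact metrisable $K$-space in which the point at infinity is fixed.

\begin{theorem}\label{thm:multiplicity}
The following $\Cst$-algebras have no Hausdorff \'etale model:
\begin{enumerate}[label=\textup{\roman*)}]
\item the crossed product $C(Z_K)\rtimes K$, for $K=\mathrm{SU}(2)$ and for $K=\mathrm{SO}(3)$;
\item the algebra of all sequences of continuous sections of $\End(V)$ that converge uniformly to a constant multiple of the identity.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $A$ be one of these algebras. It is liminal. For each $j\in\N$ it has a central multiplier projection $z_j$ such that $z_jA$ is Morita equivalent to $C(W)$. The quotient $A_\infty=A/\bigoplus_jz_jA$ is $\Cst(K)$ in case (i) and $\C$ in case (ii).

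The group $K_0(A_\infty)$ has a basis of classes of minimal projections, which lift to projections $e_\tau\in A$ with $[z_je_\tau]=[V_\tau]$ in $K^0(W)$. In case (i), $\tau$ runs through the irreducible representations of $K$, all of which are self-dual, and $e_\tau\in\Cst(K)\subseteq A$. In case (ii), the only index $\tau$ is the standard representation of $\mathrm{SU}(2)$, and $e_\tau=1$. Fix an index $\tau_0$ that is a non-trivial representation.

Suppose that $A$ is Morita equivalent to a $\Cst$-algebra $B$ of $(G,L)$, with $G$ Hausdorff. Write $z_j$ also for the corresponding multipliers of $B$, and $B_\infty$ for the corresponding quotient. We identify the K-theory of $A$ with that of $B$.

The algebra $B_\infty$ is a $c_0$-direct sum of algebras of compact operators. So the image of $C_0(X)$ in it is $C_0(F)$ for a closed discrete set $F\subseteq X$. Pick a point $y\in F$ in the orbit that supports the irreducible representation of $B_\infty$ with index $\tau_0$. Choose a real-valued $f\in C_c(X)$ with $f(y)=1$ and $f=0$ on the rest of $F$. The image of $f$ in $B_\infty$ is a projection. Its class is the image of a finite sum $\sum_\tau k_\tau[e_\tau]$ with $k_\tau\ge0$ and $k_{\tau_0}>0$.

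We have $f^2-f\in\bigoplus_jz_jB$. So for large $j_0$, the spectrum of $(1-\sum_{j\le j_0}z_j)f$ does not contain $1/2$. Let $p\in B$ be its spectral projection for $(1/2,\infty)$. The class $[p]-\sum_\tau k_\tau[e_\tau]$ vanishes in $K_0(B_\infty)$, so it comes from $\bigoplus_jK_0(z_jB)$. Hence
\[
[z_jp]=\sum_\tau k_\tau[V_\tau]\quad\text{in }K^0(W)
\]
for all large $j$. By~\eqref{eq:dynkin}, the restriction of this class to $S$ has non-zero second Chern class. This contradicts Proposition~\ref{prop:chern} for $z=z_j$.
\end{proof}

\begin{remark}
The algebra in (ii) is separable and unital. It has one character, and its other irreducible representations have dimension two. It is the unitisation of an algebra that is Morita equivalent to $C_0(\N\times W)$, so Fell's condition fails only at the character. Separable Fell algebras have Hausdorff \'etale models~\cite{HKS}. Hence neither the dimension nor the number of exceptional points can be lowered.
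\end{remark}

\subsection{Transformation groups}

The positive half of the theorem on Lie groups is an application of the standard passage from gradings to groupoids.

\begin{proposition}\label{prop:torus}
Let $\Gamma$ be a locally compact group with a compact open normal abelian subgroup $T$. Let $Z$ be a locally compact Hausdorff $\Gamma$-space. Then $B=C_0(Z)\rtimes_{\textup r}\Gamma$ is isomorphic to the reduced $\Cst$-algebra of a twisted Hausdorff \'etale groupoid.
\end{proposition}

\begin{proof}
Let $u_g$, $g\in\Gamma$, be the canonical unitary multipliers of $B$. For $\chi\in\widehat T$, let $p_\chi\in\Cst(T)$ be the minimal projection with $u_tp_\chi=\chi(t)p_\chi$. Let $C_0(Z)^\psi$ be the space of functions with $t\cdot f=\psi(t)f$ for all $t\in T$. Then
\[
fp_\chi=p_{\psi\chi}f\quad(f\in C_0(Z)^\psi),\qquad u_gp_\chi u_g^*=p_{g\chi},\qquad u_gC_0(Z)^\psi u_g^*=C_0(Z)^{g\psi}.
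\]
Let $\Lambda$ be the discrete group $\widehat T\rtimes(\Gamma/T)$. For $\kappa=(\psi,gT)\in\Lambda$, let $B_\kappa$ be the closed span of the elements $fp_\chi u_g$ with $f\in C_0(Z)^\psi$ and $\chi\in\widehat T$. The relations above give $B_\kappa B_{\kappa'}\subseteq B_{\kappa\kappa'}$ and $B_\kappa^*=B_{\kappa^{-1}}$. The $B_\kappa$ span a dense subspace, and $B_1$ is commutative, say $B_1=C_0(X)$.

Restriction to the open subgroup $T$ is a faithful conditional expectation $B\to C_0(Z)\rtimes T$. Follow it by the map $b\mapsto\int_Tu_tbu_t^*\,\mathrm dt$. This gives a faithful conditional expectation $B\to B_1$ that vanishes on $B_\kappa$ for $\kappa\ne1$.

Each $B_\kappa$ is a Hilbert bimodule over $C_0(X)$. So it is the space of sections of a line bundle over an open subset of $X$, and its two module structures differ by a partial homeomorphism of $X$. These partial homeomorphisms form a partial action of $\Lambda$. Its transformation groupoid $G\subseteq\Lambda\times X$ is Hausdorff and \'etale. The operations of $B$ make the union of the line bundles a Fell line bundle $L$ over $G$; compare~\cite{BE}.

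Now $C_c(G,L)$ is a dense $*$-subalgebra of $B$. On it, our conditional expectation is the restriction to $X$. Since the expectation is faithful, the norm of $B$ is the reduced norm.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a second countable Lie group with identity component $\Gamma^0$. The following are equivalent:
\begin{enumerate}[label=\textup{\roman*)}]
\item $\Gamma^0$ is a torus, possibly trivial;
\item for every locally compact Hausdorff $\Gamma$-space $Z$, the algebra $C_0(Z)\rtimes_{\textup r}\Gamma$ is isomorphic to the reduced $\Cst$-algebra of a twisted Hausdorff \'etale groupoid;
\item for every second countable locally compact Hausdorff $\Gamma$-space $Z$, the algebra $C_0(Z)\rtimes_{\textup r}\Gamma$ has a Hausdorff \'etale model.
\end{enumerate}
If $\Gamma^0$ is not compact, then there is a second countable $Z$ for which $C_0(Z)\rtimes_{\textup r}\Gamma$ has no \'etale model at all.
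\end{theorem}

\begin{proof}
Proposition~\ref{prop:torus} shows that (i) implies (ii), and (ii) clearly implies (iii).

Let $K\subseteq\Gamma$ be a closed subgroup, let $Z_0$ be a second countable locally compact Hausdorff $K$-space, and put $Z=\Gamma\times_KZ_0$. The bispace $\Gamma\times Z_0$ is an equivalence between the groupoids $\Gamma\ltimes Z$ and $K\ltimes Z_0$. So $C_0(Z)\rtimes_{\textup r}\Gamma$ and $C_0(Z_0)\rtimes_{\textup r}K$ are Morita equivalent~\cite{MRW,SW}.

If $\Gamma^0$ is not compact, then it contains a closed subgroup $K\cong\R$ by~\cite{Iwasawa}. Take $Z_0=(-\infty,\infty]$ and apply Corollary~\ref{cor:axb}. This proves the last assertion. If $\Gamma^0$ is compact and not abelian, then any root gives a closed subgroup $K$ isomorphic to $\mathrm{SU}(2)$ or $\mathrm{SO}(3)$. Take $Z_0=Z_K$ and apply Theorem~\ref{thm:multiplicity}(i). Thus (iii) fails whenever (i) fails.
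\end{proof}

\section{Examples}

\begin{example}[The Toeplitz algebra]
The Toeplitz algebra $\mathcal T$ is an extension of $C(\T)$ by $\Comp$ with non-zero index map. Its diagonal operators form a Cartan subalgebra; see~\cite{KS} for a study of its Cartan subalgebras. The associated groupoid has isotropy group $\Z$ at infinity, and the circle is the dual of this group. So thinness cannot be dropped from Theorem~\ref{thm:index}.

Let $\mathcal T_0$ be the ideal of Toeplitz algebra elements whose symbol vanishes at $1\in\T$. It is an extension of $C_0(\R)$ by $\Comp$ with non-zero index map, so it has no \'etale model. Thus an ideal of codimension one in a $\Cst$-algebra with a Cartan subalgebra need not have an \'etale model.
\end{example}

\begin{example}[Affine groups]
For a local field $k$, the $\Cst$-algebra of $k\rtimes k^\times$ is $C_0(\hat k)\rtimes k^\times$. We claim that it has an \'etale model if and only if $k$ is non-archimedean.

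If $k$ is non-archimedean, then $k^\times$ has a compact open subgroup and Proposition~\ref{prop:torus} applies.

Let $k$ be $\R$ or $\C$. The open orbit in $\hat k$ gives an ideal $\Comp$. The quotient $\Cst(k^\times)$ is commutative, and its spectrum is a countable disjoint union of lines, which is thin. Write $k^\times=\R\times U$ with $U$ compact. By~\cite{Connes} and the Green--Julg theorem, the $K_0$-group of the crossed product is the equivariant K-theory group $K^1_U(\hat k)$.

For $k=\C$, this group is zero by Bott periodicity, so the index map is onto. For $k=\R$, the algebra $C_0(\R)\rtimes\{\pm1\}$ is an extension of $\C^2$ by $M_2(C_0(0,\infty))$, and the exponential map $\Z^2\to\Z$ of this extension is onto. So $K^1_U(\hat k)=0$ again. In both cases Theorem~\ref{thm:index} rules out an \'etale model.
\end{example}

\begin{example}[Foliations]
The $\Cst$-algebra of a foliation is Morita equivalent to that of the restriction of the holonomy groupoid to a complete transversal~\cite{HS}. This restriction is \'etale, but it need not be Hausdorff. Corollary~\ref{cor:axb} covers that case. So no foliation has a $\Cst$-algebra that is stably isomorphic to the $\Cst$-algebra of the $ax+b$ group.
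\end{example}

\begin{example}[Essentially normal operators]
Let $T$ be an essentially normal operator on $\ell^2$ whose essential spectrum $Y$ is thin, and let $A=\Cst(T,1)+\Comp$. Then $A$ has an \'etale model if and only if $T$ is the sum of a normal operator and a compact one.

Indeed, suppose that $A$ has an \'etale model. Then $T-\mu$ has index zero for all $\mu\notin Y$ by Theorem~\ref{thm:index}. So $T$ is normal plus compact by the Brown--Douglas--Fillmore theorem~\cite{BDF}. Conversely, such an operator is diagonal plus compact in a suitable basis, by the Weyl--von Neumann--Berg theorem. The diagonal operators in $A$ then form a Cartan subalgebra.

Take for $Y$ a pseudo-circle, which contains no arcs and separates the plane. By~\cite{BDF}, there is an essentially normal $T$ with essential spectrum $Y$ and with non-zero index on a bounded component of $\C\setminus Y$. Then $A$ is a separable unital $\Cst$-algebra of type~I with no \'etale model, Hausdorff or not.
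\end{example}

\end{document}
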